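# The ant in a continuum labyrinth: failure of the Alexander–Orbach conjecture for the critical Boolean model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Alexander–Orbach (AO) conjecture asserts that diffusion on a critical percolation cluster has spectral dimension $4/3$. For Bernoulli percolation on high-dimensional lattices this is a theorem of Kozma and Nachmias. In 1985, Halperin, Feng and Sen predicted that transport in continuum percolation can leave the lattice universality class, because parts of a cluster may be joined by arbitrarily narrow necks. We prove this for reflecting Brownian motion on the incipient infinite cluster of the Poisson Boolean model, in all large dimensions $d$. When the grains are balls, the quenched spectral dimension is $8/(d+2)$, the annealed one is $4/(d-2)$, and the displacement at time $t$ has order $t^{1/(d+2)}$. When the grains are cubes, the quenched spectral dimension is $4/3$. So even above the upper critical dimension, the validity of the AO conjecture depends on the shape of the grain. The only mean field input needed for the spectral dimensions is the susceptibility bound $\gamma=1$.

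## 1. Introduction

A particle diffusing in a critical percolation cluster, de Gennes' "ant in the labyrinth", is slowed by dead ends and bottlenecks at every scale. The standard measure of this effect is the spectral dimension $d_s$, defined by the decay $p_t(0,0)=t^{-d_s/2+o(1)}$ of the heat kernel. Alexander and Orbach [AO] conjectured that $d_s=4/3$. This is now expected to be correct above the upper critical dimension six.

In the mean field regime the conjecture has been confirmed in one model after another. Critical trees were treated by Kesten [Ke] and by Barlow and Kumagai [BK], oriented percolation by Barlow, Járai, Kumagai and Slade [BJKS], and bond percolation by Kozma and Nachmias [KN]. It also survives the long range correlations of the Gaussian free field [GN, GJ]. For recent progress on planar clusters and on near-critical lattice diffusivity, see [DMMY, GHL].

All these are walks on graphs with unit conductances. Halperin, Feng and Sen [HFS, FHS] observed that continuous media can behave differently. A passage in a continuum cluster can have any width $\delta>0$, and its conductance is then a power $\delta^\beta$. The resistance across a critical cluster of diameter $R$ is predicted to be the larger of its lattice value and $R^{\beta/\nu}$, where $\nu$ is the correlation length exponent [St, MGM]. This is supported by field theory [SJ] and by simulations [HFF].

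For a union of overlapping balls, the "inverted Swiss cheese" of [FHS], one has $\beta=(d-2)/2$. In high dimensions $\nu=1/2$, the mass of the cluster is $R^4$, and the lattice resistance is $R^2$. The prediction then gives resistance $R^{d-2}$, crossing time $R^{d+2}$ and spectral dimension $8/(d+2)$.

On the rigorous side, Heydenreich, van der Hofstad, Last and Matzke [HHLM] established mean field behavior for the Boolean model in high dimensions, and further static exponents were obtained in [CD]. Reflecting diffusions have been studied on supercritical continuum clusters [Ta1, Ta2], and walks on critical trees with heavy-tailed decorations in [Ar]. To our knowledge, no diffusion exponent has been determined for a critical Boolean cluster.

*In this article we prove the predicted exponents for balls in all large dimensions, and show that for cubes the AO value is restored.*

### 1.1. Models

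Fix $d\ge7$. Let $\|\cdot\|$ be either the Euclidean norm $|\cdot|$ (the case of *balls*) or the supremum norm (the case of *cubes*). Set
$$G_x=\{z:\|z-x\|<1/2\},\qquad N_x=\{z:\|z-x\|<1\}.$$
Under $\mathbb P_\lambda$, let $\eta$ be a Poisson process of intensity $\lambda$ on $\mathbb R^d$, and let $\eta^0=\eta\cup\{0\}$. Join two points $x,y$ by an edge, written $x\sim y$, if the grains $G_x$ and $G_y$ overlap, that is, if $y\in N_x$. Let $\mathcal C$ be the cluster of $0$ in $\eta^0$, and put
$$D=\bigcup_{x\in\mathcal C}G_x,\qquad \chi(\lambda)=\mathbb E_\lambda|\mathcal C|.$$
If $\lambda_c$ is the critical intensity, then $\chi(\lambda)<\infty$ for $\lambda<\lambda_c$, and $\chi(\lambda)\to\infty$ as $\lambda\uparrow\lambda_c$ (see [HHLM]). We work under the following hypothesis throughout.

**Assumption 1.** There is $C_0$ such that $\chi(\lambda)\le C_0(\lambda_c-\lambda)^{-1}$ for all $\lambda<\lambda_c$.

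This is expected for all $d\ge7$. It is a theorem, for both grains, once $d$ is at least a constant $d_0$ (Proposition 2.1).

We construct the incipient infinite cluster (IIC) by size-biasing, as van der Hofstad and Járai [HJ] did on the lattice. For $\lambda<\lambda_c$ let
$$\mathbb Q_\lambda(F)=\chi(\lambda)^{-1}\,\mathbb E_\lambda\big[|\mathcal C|;F\big].$$
An event is *local* if it depends only on the points in a bounded set. We write $\mathbb P_{\rm IIC}$ for any probability measure such that, along some sequence $\lambda_n\uparrow\lambda_c$, we have $\mathbb Q_{\lambda_n}(F)\to\mathbb P_{\rm IIC}(F)$ for all local $F$. Such measures exist, and $\mathcal C$ is almost surely infinite under each of them (Lemma 2.2).

The ant is reflecting Brownian motion $X$ in $D$. We use only its semigroup $P_t$, which is the self-adjoint sub-Markov semigroup on $L^2(D)$ associated with the form
$$\mathcal E(f)=\tfrac12\int_D|\nabla f|^2,\qquad f\in H^1(D).$$
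Its kernel $p_t(x,y)$ is smooth inside $D$, and $\mathbf P_0(X_t\in A)=\int_{A\cap D}p_t(0,y)\,dy$.

### 1.2. Main results

Theorems 1 and 2 hold unconditionally for $d\ge d_0$, and in any dimension $d\ge7$ in which Assumption 1 holds. All three theorems apply to every choice of $\mathbb P_{\rm IIC}$.

**Theorem 1 (Balls).** *Let the grains be balls. Then $\mathbb P_{\rm IIC}$-a.s.,*
$$\lim_{t\to\infty}\frac{\log p_t(0,0)}{\log t}=-\frac4{d+2}.$$
*Moreover, there are $c,C>0$ such that for all $t\ge3$ and $M\ge1$,*
$$\mathbb P_{\rm IIC}\Big(M^{-1}\le t^{4/(d+2)}p_t(0,0)\le M\Big)\ge1-CM^{-1/8},\tag{1.1}$$
$$c\,t^{-2/(d-2)}\le\mathbb E_{\rm IIC}\,p_t(0,0)\le C\,t^{-2/(d-2)}.\tag{1.2}$$

**Theorem 2 (Cubes).** *Let the grains be cubes. Then $\mathbb P_{\rm IIC}$-a.s.,*
$$\lim_{t\to\infty}\frac{\log p_t(0,0)}{\log t}=-\frac23.$$

**Theorem 3 (Displacement).** *Let the grains be balls and let $d\ge d_0$. Then*
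$$\lim_{M\to\infty}\liminf_{t\to\infty}\ \mathbb E_{\rm IIC}\,\mathbf P_0\Big(M^{-1}\le t^{-1/(d+2)}|X_t|\le M\Big)=1.$$

For balls the spectral dimension is thus less than $1$, and it tends to $0$ as $d\to\infty$. The quenched and annealed exponents differ, although the two formulas agree at $d=6$.

The constant $d_0$ comes from [HHLM] and is not explicit. We do not prove that $\mathbb P_{\rm IIC}$ is unique. We also do not treat the vacant set, or the supercritical conductivity exponent.

### 1.3. Idea of proofs

Consider balls, and call $1-|x-y|$ the *width* of the edge $xy$. Deleting all edges of width at most $\varepsilon$ has the same effect, after a dilation, as multiplying $\lambda$ by $(1-\varepsilon)^d$. Under the IIC measure, the remaining cluster $K$ of the origin should therefore have about $\varepsilon^{-2}$ points. To escape, the ant must cross a neck of resistance at least $\varepsilon^{-\beta}$. This suggests that the heat kernel is about $\varepsilon^2$ at time $\varepsilon^{-2-\beta}$. Three arguments make this precise.

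**Traps.** About $\varepsilon^{-1}$ narrow necks leave $K$, and adding up their conductances gives the wrong exponent. We instead attach to $K$ every component of its complement except the one that leads far away. The resulting set still has about $\varepsilon^{-2}$ points, but only a bounded number of exits.

**Averaging over radii.** For the upper bound on the heat kernel, we need many points within a given resistance of the origin. First moment bounds along paths are of no use, since the resistance of a neck has infinite mean. We explore in order of resistance, and bound the IIC measure by the size of the frontier. One neck can stay on the frontier over a long range of radii, so we average over the radius. Averaging over levels is the device used by Ganguly and Nam [GN] to control large loops. It refines the choice of a thin sphere in [KN].

**Averaging over cuts.** For cubes, no single neck is an obstacle. We build traps by deleting points at random, and average the resulting test functions. This is a test function form of the Nash-Williams inequality for overlapping cutsets [GN, Proposition 6.2].

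### 1.4. Organization of the article

Section 2 collects percolation estimates. Section 3 relates the heat kernel to the resistances of necks. Section 4 bounds the volume of resistance balls, and Section 5 constructs traps. The theorems are proved in Section 6. The appendix deduces our mean field input from [HHLM].

### 1.5. Notations

We write $|A|$ for cardinality and $\operatorname{vol}$ for Lebesgue measure. The open Euclidean ball with center $y$ and radius $R$ is $B_R(y)$, and $B_R=B_R(0)$. Inner products and norms of functions are taken over $D$. We set
$$\beta=\frac{d-2}2\ge\frac52,\qquad b=\begin{cases}\beta&\text{for balls,}\\1&\text{for cubes.}\end{cases}$$
The constants $c,C$ depend only on $d$, the grain and $C_0$. Integer parts are omitted. When $\lambda$ is fixed we write $\chi=\chi(\lambda)$.

## 2. Preliminaries

We use the Mecke equation and the Harris–FKG inequality for Poisson processes, both of which can be found in [LP].

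### 2.1. Mean field input

Let $\Theta_\lambda(W)=\mathbb E_\lambda|\mathcal C\cap W|$ be the mean measure of the cluster.

**Proposition 2.1** ([HHLM]; see the appendix). *There is $d_0\ge7$ such that for $d\ge d_0$, Assumption 1 holds for both grains. For balls, uniformly in $\lambda<\lambda_c$,*
$$|\widehat\Theta_\lambda(k)|\le C(1+|k|^{-2}),\qquad\int|x|^2\,\Theta_\lambda(dx)\le C\chi(\lambda)^2.\tag{2.1}$$

The bounds (2.1) are needed only for Theorem 3.

### 2.2. Explorations

For a point $y$ and a point process $\xi$, let $\mathcal C(y;\xi)$ be the cluster of $y$ in $\xi\cup\{y\}$. If $\xi$ is Poisson with intensity at most $\lambda$ everywhere, this cluster is stochastically contained in $y+\mathcal C$ under $\mathbb P_\lambda$.

An *exploration* of $\mathcal C(y;\xi)$ starts with $x_1=y$. At step $k$ it *processes* $x_k$ by revealing $\xi$ in $U_k\setminus U_{k-1}$, where $U_k=N_{x_1}\cup\dots\cup N_{x_k}$. The points found are the *children* of $x_k$. Points that have been found but not processed are *active*, and form the set $A_k$. The next point $x_{k+1}$ is chosen from $A_k$ using the information $\mathcal F_k$ revealed so far. The exploration ends when no active point remains.

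Given $\mathcal F_k$, the process $\xi$ outside $U_k$ has its original law. So for the exploration of $\mathcal C$, a stopping time $T\le|\mathcal C|$ and a function $g\ge0$,
$$\mathbb E_\lambda\sum_{k\le T}\ \sum_{y\text{ child of }x_k}g(x_k,y)=\lambda\,\mathbb E_\lambda\sum_{k\le T}\int_{U_k\setminus U_{k-1}}g(x_k,y)\,dy.\tag{2.2}$$
Every unprocessed point of $\mathcal C$ lies in $\mathcal C(a;\eta\setminus U_T)$ for some $a\in A_T$. Indeed, one takes $a$ to be the last point in $U_T$ of a path from the origin. Hence $\mathbb E_\lambda[|\mathcal C|\mid\mathcal F_T]\le T+\chi|A_T|$, and
$$\mathbb Q_\lambda(F)\le\mathbb E_\lambda\big[|A_T|+T/\chi\,;\,F\big]\qquad\text{for }F\in\mathcal F_T.\tag{2.3}$$

**Lemma 2.2.** *A measure $\mathbb P_{\rm IIC}$ exists. Under any such measure $\mathcal C$ is a.s. infinite, and for events $F$ depending only on $\eta\cap B_R$,*
$$\mathbb P_{\rm IIC}(F)\le\mathbb E_{\lambda_c}\big[|\eta^0\cap B_R|;F\big].\tag{2.4}$$

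*Proof.* Every point of $\mathcal C$ lies in $\mathcal C(a;\eta\setminus B_R)$ for some $a\in\eta^0\cap B_R$. Thus $\mathbb Q_\lambda(F)\le\mathbb E_\lambda[|\eta^0\cap B_R|;F]$, which gives (2.4) in the limit. It also shows that, on $B_R$, the densities of $\mathbb Q_\lambda$ with respect to $\mathbb P_{\lambda_c}$ are bounded in $L^2$. Weak compactness, a diagonal argument and Kolmogorov's extension theorem give existence. Finally, the event $\{|\mathcal C|\le n\}$ is local and has $\mathbb Q_\lambda$-probability at most $n/\chi\to0$. ∎

### 2.3. Cluster size

The next lemma uses the relative entropy method of Dewan and Muirhead [DM] and Hutchcroft [Hu]. Its first bound says that the volume exponent is at most its mean field value; compare [CD].

**Lemma 2.3.** *Let $\lambda\in[\lambda_c/2,\lambda_c]$, let $\xi$ be Poisson with intensity $\lambda$ on a Borel set $V$, and let $H=\mathcal C(y;\xi)$. For $n\ge1$,*
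$$\mathbb E\big[|H|\wedge n\big]\le C\sqrt n.\tag{2.5}$$
*If (2.1) holds, then for $R\ge1$,*
$$\mathbb E\big[|H\setminus B_R(y)|\,;\,|H|\le n\big]\le C(n/R)^{2/3}.\tag{2.6}$$

By monotonicity, (2.5) holds for every Poisson process of intensity at most $\lambda_c$.

*Proof.* Let $0<\theta\le\lambda_c/4$, and let $\mathbb E'$ refer to the intensity $\lambda'=\lambda-\theta$ on $V$. Explore $H$ up to time $T=|H|\wedge n$. The relative entropy of the law of this exploration at $\lambda'$, with respect to its law at $\lambda$, equals
$$\mathbb E'[\operatorname{vol}(V\cap U_T)]\,\big(\lambda'\log(\lambda'/\lambda)+\theta\big)\le C\chi(\lambda')\theta^2\le C\theta.$$
Relative entropy dominates the squared Hellinger distance. So every $\mathcal F_T$-measurable $F\in[0,1]$ satisfies $\sqrt{\mathbb EF}\le\sqrt{\mathbb E'F}+C\sqrt\theta$, and hence
$$\mathbb EF\le2\,\mathbb E'F+C\theta.$$
For (2.5), take $F=(|H|\wedge n)/n$, so that $\mathbb E'F\le C/(\theta n)$, and choose $\theta=\lambda_cn^{-1/2}/4$. For (2.6), take $F=|H\setminus B_R(y)|\mathbf 1_{|H|\le n}/n$. Then $\mathbb E'F\le C/(\theta^2R^2n)$ by (2.1), and we choose $\theta=\lambda_c(nR^2)^{-1/3}/4$. ∎

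We also need a version of the tree graph inequality of Aizenman and Newman [AN]. Let $\omega$ be the sum of the Dirac mass at $0$ and Lebesgue measure on $N_0$.

**Lemma 2.4.** *For $\lambda<\lambda_c$ and Borel $W$,*
$$\mathbb E_\lambda\big[|\mathcal C\cap W|\,|\mathcal C|\big]\le C\chi\,(\Theta_\lambda*\omega*\Theta_\lambda)(W).$$
*In particular $\mathbb E_\lambda|\mathcal C|^2\le C\chi^3$. If (2.1) holds, then*
$$\mathbb E_{\rm IIC}|\mathcal C\cap B_R|\le CR^4\qquad(R\ge1).\tag{2.7}$$

*Proof.* Explore depth first, always processing a most recently found active point. The descendants of a point $a$, including $a$ itself, are then processed consecutively. They belong to the cluster of $a$ in the region that is unrevealed when $a$ is chosen. Given the past at that time, the expected number of them in $W$ is at most $\Theta_\lambda(W-a)$.

Classify the pairs $(x,z)\in(\mathcal C\cap W)\times\mathcal C$ by their last common ancestor $w$. Given that $w$ has children $a_1,\dots,a_n$, conditioning successively on their subtrees bounds the expected number of such pairs by
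$$\Big(\mathbf 1_W(w)+\sum_i\Theta_\lambda(W-a_i)\Big)(1+n\chi).$$
The children form a Poisson process of intensity at most $\lambda$ on $N_w$. Averaging over them gives at most $C\chi(\omega*\Theta_\lambda)(W-w)$. Summing over $w$ proves the first claim.

For (2.7), bound $\mathbf 1_{B_R}(x)$ by $e^{1-|x|^2/R^2}$. Since $d>4$,
$$(\Theta_\lambda*\omega*\Theta_\lambda)(B_R)\le CR^d\int e^{-R^2|k|^2/4}(1+|k|^{-2})^2\,dk\le CR^4.$$
Thus $|\mathcal C\cap B_R|$ has $\mathbb Q_\lambda$-mean at most $CR^4$. This variable is an increasing limit of bounded local variables, so the bound passes to $\mathbb P_{\rm IIC}$. ∎

### 2.4. An averaged heat kernel

Let $\phi$ be the uniform probability density on $B_{1/4}$, and set
$$q_t=\langle\phi,P_t\phi\rangle.$$
Then $q_t$ is non-increasing, $q_t\le\|\phi\|_2^2$, and $q_{2t}=\|P_t\phi\|_2^2$. Since $B_{1/2}\subset D$, the interior parabolic Harnack inequality [Mo] gives
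$$\sup_{B_{1/4}}u(t,\cdot)\le C\inf_{B_{1/4}}u(t+1,\cdot)\qquad(t\ge1)\tag{2.8}$$
for every solution $u\ge0$ of the heat equation in $(0,\infty)\times D$. Apply this in each variable of the heat kernel. Using the monotonicity of $q_t$, we obtain
$$cq_t\le p_t(0,0)\le Cq_t\qquad(t\ge3).\tag{2.9}$$

## 3. Necks and resistance

For a bounded open set $O$, let
$$I(O)=\operatorname{vol}(O)^{-2}\iint_{O\times O}|u-w|^{2-d}\,du\,dw.$$
Define the *resistance* of an edge by $r(x,y)=1+I(G_x\cap G_y)$. Note that $r\ge1$, and that $r(x,y)\le C$ when $\|x-y\|\le1/2$.

Let $\rho(x)$ be the least total resistance of a path from $0$ to $x$. The *resistance ball* and its volume are
$$\mathcal B(s)=\{x\in\mathcal C:\rho(x)\le s\},\qquad\mathsf V(s)=\operatorname{vol}\Big(\bigcup_{x\in\mathcal B(s)}N_x\Big).$$
Both are local, because $r\ge1$.

The main result of this section is deterministic. Its first part adapts the on-diagonal argument for strongly recurrent graphs in [BCK].

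**Proposition 3.1.** *There is $C_1$ with the following property. Let $1\le v\le t$, and suppose that either $v=1$ or $\mathsf V(t/v)\ge v$. Then $q_t\le C_1/v$. Moreover, every $f\in H^1(D)$ with $\langle\phi,f\rangle=1$ satisfies*
$$\big|1-\langle P_t\phi,f\rangle\big|\le C_1\sqrt{t\,\mathcal E(f)/v}.\tag{3.1}$$

It follows quickly from the next lemma.

**Lemma 3.2.** *If $s\ge1$ and $\mathsf V(s)\ge v$, then for $f\in H^1(D)$,*
$$|\langle\phi,f\rangle|\le C\sqrt{s\,\mathcal E(f)}+C\min\big\{\|f\|_1/v,\ \|f\|_2/\sqrt v\big\}.$$

*Proof of Proposition 3.1.* Let $g=f-P_tf$. The spectral theorem gives
$$\mathcal E(P_t\phi)\le q_t/t,\qquad\mathcal E(g)\le\mathcal E(f),\qquad\|g\|_2^2\le t\,\mathcal E(f).$$
The left side of (3.1) equals $|\langle\phi,g\rangle|$. If $v=1$, the two claims follow from $q_t\le\|\phi\|_2^2$ and the Cauchy–Schwarz inequality.

Otherwise, apply Lemma 3.2 with $s=t/v$. For the function $P_t\phi$, whose $L^1$ norm is at most $1$, it gives $q_t\le C\sqrt{q_t/v}+C/v$. Hence $q_t\le C/v$. For the function $g$ it gives (3.1). ∎

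*Proof of Lemma 3.2.* Write $f_x$ for the average of $f$ over $G_x$, and $\mathcal E_x=\int_{G_x}|\nabla f|^2$.

**Step 1. One neck.** Since $G_x$ is convex, [GT, Lemma 7.16] gives
$$|f(u)-f_x|\le C\int_{G_x}|\nabla f(z)|\,|u-z|^{1-d}\,dz\qquad\text{for a.e. }u\in G_x.$$
Average this over $u\in O=G_x\cap G_y$. Then apply the Cauchy–Schwarz inequality and the identity
$$\int_{\mathbb R^d}|u-z|^{1-d}|w-z|^{1-d}\,dz=c\,|u-w|^{2-d}.$$
The average of $f$ over $O$ therefore differs from $f_x$ by at most $C\sqrt{I(O)\mathcal E_x}$. The same holds for $y$, so
$$|f_x-f_y|^2\le C\,r(x,y)(\mathcal E_x+\mathcal E_y).\tag{3.2}$$

**Step 2. One path.** Let $x\in\mathcal B(s)$, and take a path of least resistance from $0$ to $x$. Tile space by congruent cubes of Euclidean diameter $1/2$. Suppose one tile contains $j\ge2$ points of the path. The first and last of them are joined by an edge of resistance at most $C$, while the path between them has resistance at least $j-1$. By minimality, $j\le C$.

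Thus the grains along the path have bounded overlap. Summing (3.2) along the path with the Cauchy–Schwarz inequality gives $|f_0-f_x|^2\le Cs\,\mathcal E(f)$. Also $|\langle\phi,f\rangle-f_0|^2\le C\mathcal E(f)$, by the Poincaré inequality on $G_0$.

**Step 3. Choice of the endpoint.** Let $\mathcal N\subset\mathcal B(s)$ be a maximal subset whose grains are disjoint. Every point of $\mathcal B(s)$ is equal or adjacent to a point of $\mathcal N$, so $v\le\mathsf V(s)\le C|\mathcal N|$. By disjointness, $\min_{x\in\mathcal N}|f_x|$ is at most $C\|f\|_1/v$ and at most $C\|f\|_2/\sqrt v$. Together with Step 2, this proves the lemma. ∎

The shape of the grain enters through the distribution of $r$.

**Lemma 3.3.** *For $s\ge1$,*
$$\kappa(s):=\int_{N_0}\min\{1,r(0,y)/s\}\,dy\le Cs^{-1/b}.$$

*Proof.* For balls, let $\delta=1-|y|$. Use coordinates $(z_1,z')$ centered at $y/2$, with first axis along $y$. The overlap contains the cylinder $\{|z_1|<\delta/4,\ |z'|<\sqrt\delta/4\}$, and is contained in $\{|z_1|<\delta/2,\ |z'|<\sqrt\delta\}$. These cylinders have comparable volumes.

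So $I$ is at most a constant times the average of $|u'-w'|^{2-d}$ over a ball of radius $\sqrt\delta$ in $\mathbb R^{d-1}$. This average equals $C\delta^{-\beta}$. Since $\beta>1$,
$$\kappa(s)\le C\int_0^1\min\{1,\delta^{-\beta}/s\}\,d\delta\le Cs^{-1/\beta}.$$

For cubes, the overlap is a box with sides $a_i=1-|y_i|$. The difference of two independent uniform points of this box has density at most $\prod_ia_i^{-1}\mathbf 1_{|z_i|<a_i}$. Integrating over the $a_i$ gives
$$\int_{N_0}I(G_0\cap G_y)\,dy\le2^d\int_{(-1,1)^d}|z|^{2-d}\prod_i\log\frac1{|z_i|}\,dz.$$
This is finite by Hölder's inequality. Hence $r(0,\cdot)$ is integrable, and $\kappa(s)\le C/s$. ∎

## 4. Volume of resistance balls

**Proposition 4.1.** *For $s,v\ge1$,*
$$\mathbb P_{\rm IIC}\big(\mathsf V(s)<v\big)\le Cs^{-1/b}\sqrt v.$$

*Proof.* Fix $\lambda\in[\lambda_c/2,\lambda_c)$. The proof has three steps.

**Step 1. Setup.** Explore $\mathcal C$ by Dijkstra's rule: always process the active point $y$ that minimizes $\rho(x)+r(x,y)$ over processed $x\sim y$. The points are then processed in non-decreasing order of $\rho$, and $\rho(x_{k+1})$ is $\mathcal F_k$-measurable. In particular, $T_\sigma=|\mathcal B(\sigma)|$ is a stopping time for each $\sigma\ge0$.

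Let $T$ be the first $k$ with $\operatorname{vol}(U_k)\ge v$, and let $T=|\mathcal C|$ if there is no such $k$. For $\sigma\le s$, the event $F_\sigma=\{\mathsf V(\sigma)<v\}$ belongs to $\mathcal F_{T_\sigma}$ and contains $F_s$. On it we have $T_\sigma\le T$. So (2.3) gives
$$\mathbb Q_\lambda(F_s)\le\mathbb E_\lambda\big[|A_{T_\sigma}|;F_\sigma\big]+\mathbb E_\lambda T/\chi.\tag{4.1}$$

**Step 2. Averaging over the radius.** On $F_\sigma$, each $y\in A_{T_\sigma}$ is a child of some $x_k$ with $k\le T$, and
$$\rho(x_k)\le\sigma<\rho(y)\le\rho(x_k)+r(x_k,y).$$
For a given $y$, this holds for at most a fraction $\min\{1,r(x_k,y)/s\}$ of the radii $\sigma\in[0,s]$. Average (4.1) over $\sigma$ and apply (2.2). This yields
$$\mathbb Q_\lambda(F_s)\le\big(\lambda\kappa(s)+1/\chi\big)\,\mathbb E_\lambda T.$$

**Step 3. Conclusion.** Every processed point other than $0$ is a child of an earlier one. Also $\operatorname{vol}(U_T)\le C(|\mathcal C|\wedge v)$. By (2.2) with $g=1$, and by (2.5),
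$$\mathbb E_\lambda T\le1+\lambda\,\mathbb E_\lambda\operatorname{vol}(U_T)\le C\sqrt v.$$
The event $F_s$ is local. Letting $\lambda\uparrow\lambda_c$ and using Lemma 3.3 finishes the proof. ∎

## 5. Traps

We now construct test functions to use in (3.1).

**Proposition 5.1.** *Let $0<\varepsilon\le1/4$ and $M\ge1$. With $\mathbb P_{\rm IIC}$-probability at least $1-CM^{-1/2}$, there is $f\in H^1(D)$ with*
$$\langle\phi,f\rangle=1,\qquad\|f\|_2^2\le CM\varepsilon^{-2},\qquad\mathcal E(f)\le\begin{cases}CM\varepsilon^\beta&\text{for balls,}\\CM\varepsilon\log(M/\varepsilon)&\text{for cubes.}\end{cases}$$
*Suppose further that the grains are balls, that (2.1) holds, and that $R\ge\varepsilon^{-1/2}$ and $\zeta>0$. At an additional cost of $C\zeta^{-1}M^2(\varepsilon R^2)^{-1/3}$ in probability, we may also require*
$$0\le f\le1,\qquad\int_{D\setminus B_{2R+2}}f^2\le C(\zeta\varepsilon^{-2}+M).\tag{5.1}$$

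Throughout this section $m=M\varepsilon^{-2}$. In the case of cubes, we *mark* each point of $\eta$ independently with probability $\varepsilon$. The origin is not marked.

**Definition 5.2.** A *trap* is a connected set $S\subset\mathcal C$ such that $0\in S$, $|S|\le2m$, and at most $M$ edges leave $S$. For balls, we require each of these edges to have length at least $1-\varepsilon$. For cubes, we require the outer endpoint of each to be marked.

The existence of a trap is a local event. Proposition 5.1 rests on two lemmas.

**Lemma 5.3.** *A trap exists with $\mathbb P_{\rm IIC}$-probability at least $1-CM^{-1/2}$. In the setting of (5.1), and at the additional cost stated there, it can be chosen with $|S\setminus B_{2R+1}|\le\zeta\varepsilon^{-2}$.*

**Lemma 5.4.** *Let the grains be balls. Suppose that $S\subset\mathcal C$ is finite, and that the $L$ edges leaving it all have length at least $1-\varepsilon$. Put $D_S=\bigcup_{x\in S}G_x$. Then there is $f\in H^1(D)$ with $0\le f\le1$ and $\mathcal E(f)\le CL\varepsilon^\beta$, which equals $1$ on $D_S$ and vanishes on $D\setminus D_S$ outside a set of volume at most $CL$.*

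*Proof of Proposition 5.1.* For balls, apply Lemma 5.4 to the trap given by Lemma 5.3.

For cubes, choose a trap $S$ by a fixed rule whenever one exists. Let $\partial S$ be the set of outer endpoints of the edges leaving it. Define
$$\psi_y(z)=\min\{1,(3-2\|z-y\|)_+\},\qquad f_S=\max\Big\{\mathbf 1_{D_S},\ \max_{y\in\partial S}\psi_y\Big\},$$
and put $f_S=0$ if there is no trap. Every point of $D\cap\partial D_S$ lies in $G_y$ for some $y\in\partial S$, and $\psi_y=1$ near that point. So $f_S$ is locally Lipschitz on $D$.

Let $F=\mathbb E[f_S\mid\eta]$ be the average over the marks. On $G_0$ it equals $\pi$, the conditional probability that a trap exists. By Lemma 5.3 and Markov's inequality, $\pi\ge1/2$ with probability at least $1-CM^{-1/2}$. By Jensen's inequality, $\|F\|_2^2\le Cm$.

Set $\pi_y=\mathbb P(y\in\partial S\mid\eta)$. Points of $\partial S$ are marked, so $\pi_y\le\varepsilon$. Also $\sum_y\pi_y\le M$, and $\pi_y=0$ for $y\notin B_{Cm}$. Let $\Delta$ be the largest number of points of $\eta\cap B_{Cm}$ in an axis-parallel cube of side $4$. Then
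$$|\nabla F(z)|^2\le C\Big(\sum_{y:\|y-z\|<2}\pi_y\Big)^2\le C\Delta\varepsilon\sum_{y:\|y-z\|<2}\pi_y.$$
Integrating gives $\mathcal E(F)\le C\Delta\varepsilon M$.

Under $\mathbb P_{\lambda_c}$, the probability that $\Delta>\log m$ decays faster than any power of $m$, by the Poisson tail bound. By (2.4) and the Cauchy–Schwarz inequality, its $\mathbb P_{\rm IIC}$-probability is at most $C/m$. The function $f=F/\pi$ has the required properties. ∎

*Proof of Lemma 5.3.* Fix $\lambda\in[\lambda_c/2,\lambda_c)$. The proof has four steps.

**Step 1. A subcritical core.** For balls, let $K$ be the cluster of $0$ formed by edges shorter than $1-\varepsilon$. Up to a dilation, it has the law of $\mathcal C$ at intensity $\lambda(1-\varepsilon)^d$. For cubes, let $K$ be the cluster of $0$ among the unmarked points. It has the law of $\mathcal C$ at intensity $\lambda(1-\varepsilon)$. In both cases, Assumption 1 and Lemma 2.4 give
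$$\mathbb E_\lambda|K|\le C\varepsilon^{-1},\qquad\mathbb E_\lambda|K|^2\le C\varepsilon^{-3}.\tag{5.2}$$

Given $K$, the remaining points $\xi=\eta\setminus K$ form a Poisson process. For balls, its intensity is $\lambda$ outside $\bigcup_{x\in K}B_{1-\varepsilon}(x)$ and zero inside. For cubes, its intensity is $\lambda$ outside $N(K)=\bigcup_{x\in K}N_x$ and $\varepsilon\lambda$ inside, where all its points are marked. In both cases the intensity measure $\mu$ of $\xi$ satisfies
$$\mu(N_x)\le C\varepsilon\qquad(x\in K).\tag{5.3}$$
Let $Y=\xi\cap N(K)$, and let $H_y$ be the component of $y$ in the graph on $\xi$. Then $\mathcal C=K\cup\bigcup_{y\in Y}H_y$. By the Mecke equation and (5.3),
$$\mathbb E_\lambda\Big[\sum_{x\in K}\ \sum_{y\in\xi\cap N_x}|H_y|\ \Big|\ K\Big]\le C\varepsilon|K|\chi.\tag{5.4}$$

**Step 2. The trap and its exits.** Under $\mathbb Q_\lambda$, pick $z$ uniformly from $\mathcal C$. The probability that $z\in K$ is $\mathbb E_\lambda|K|/\chi$, which tends to $0$ as $\lambda\uparrow\lambda_c$. We discard this event, and write
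$$\widehat{\mathbb E}[\,\cdot\,]=\chi^{-1}\,\mathbb E_\lambda\sum_{z\in\mathcal C\setminus K}(\,\cdot\,),$$
with $\widehat{\mathbb P}$ the corresponding measure.

Let $H$ be the component of $z$ in $\xi$, and set $S=\mathcal C\setminus H$. This set is connected and contains $0$. Every edge leaving it joins $K$ to $Y\cap H$, so it is of the type required in Definition 5.2. Let $L$ be the number of these edges. By (5.4) and (5.2),
$$\widehat{\mathbb E}L\le C\varepsilon\,\mathbb E_\lambda|K|\le C,\qquad\widehat{\mathbb P}(|K|>m)\le C\varepsilon\,\mathbb E_\lambda\big[|K|;|K|>m\big]\le C/M.$$

**Step 3. The side components.** Let $g(y,H_y)\ge0$. Let $\bar g(y)$ be the supremum of $\mathbb E\,g(y,\mathcal C(y;\xi'))$ over the restrictions $\xi'$ of $\xi$ to Borel sets. Given $K$ and one component $H_{y_0}$, the rest of $\xi$ is such a restriction. Apply the Mecke equation first at a point $y_0\in Y\cap H$, and then at a point $y\in Y\setminus H$. This gives
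$$\chi^{-1}\,\mathbb E_\lambda\Big[\sum_{z\in\mathcal C\setminus K}\ \sum_{y\in Y\setminus H}g(y,H_y)\ \Big|\ K\Big]\le C\varepsilon|K|\int_{N(K)}\bar g\,d\mu.\tag{5.5}$$
Take $g=|H_y|\wedge m$, so that $\bar g\le C\sqrt m$ by (2.5). Then
$$\widehat{\mathbb E}\big[|S\setminus K|\wedge m\big]\le C\varepsilon^2\sqrt m\ \mathbb E_\lambda|K|^2\le C\sqrt m/\varepsilon.$$
Hence $\widehat{\mathbb P}(|S\setminus K|\ge m)\le CM^{-1/2}$. With Step 2, this shows that a trap exists with $\mathbb Q_\lambda$-probability at least $1-CM^{-1/2}-o(1)$. The event is local, so the first claim follows.

**Step 4. Euclidean extent.** Now consider balls, and assume (2.1). Then $\mathbb E_\lambda|K\setminus B_R|\le C\varepsilon^{-2}R^{-2}$. Take
$$g(y,H_y)=\begin{cases}|H_y\setminus B_R(y)|\,\mathbf 1_{|H_y|\le m}&\text{if }y\in B_{R+1},\\|H_y|\wedge m&\text{otherwise.}\end{cases}$$
On the event $F=\{|K|\le m,\ |S\setminus K|<m\}$,
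$$|S\setminus B_{2R+1}|\le|K\setminus B_R|+\sum_{y\in Y\setminus H}g(y,H_y).$$
By (5.3), $\mu(N(K)\setminus B_{R+1})\le C\varepsilon|K\setminus B_R|$. Using (5.4), (5.5) and Lemma 2.3, we get
$$\begin{aligned}\widehat{\mathbb E}\big[|S\setminus B_{2R+1}|;F\big]&\le C\varepsilon m\ \mathbb E_\lambda\Big[(1+\varepsilon\sqrt m)\,|K\setminus B_R|+\varepsilon|K|\,(m/R)^{2/3}\Big]\\&\le C\varepsilon^{-2}\Big(M^{3/2}(\varepsilon R^2)^{-1}+M^{5/3}(\varepsilon R^2)^{-1/3}\Big).\end{aligned}$$
Since $\varepsilon R^2\ge1$, Markov's inequality and locality give the second claim. ∎

*Proof of Lemma 5.4.* Let $e=xy$ be an edge leaving $S$, with midpoint $c_e$. If $z$ lies in the closures of both $G_x$ and $G_y$, then by the parallelogram law
$$|z-c_e|^2\le\tfrac14\big(1-|x-y|^2\big)\le\varepsilon/2.$$
Set
$$\psi_e(z)=\min\big\{1,\ (2-|z-c_e|/\sqrt\varepsilon)_+\big\},\qquad f=\max\Big\{\mathbf 1_{D_S},\ \max_e\psi_e\Big\}.$$
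Each point of $D\cap\partial D_S$ lies in the closures of both grains of some such edge, so $f=1$ near it. Thus $f$ is locally Lipschitz on $D$, and
$$\mathcal E(f)\le\sum_e\int_{\mathbb R^d}|\nabla\psi_e|^2\le CL\varepsilon^{d/2-1}=CL\varepsilon^\beta.$$
The other properties are immediate. ∎

## 6. The Alexander–Orbach conjecture: proofs of Theorems 1–3

By (2.9), it suffices to prove Theorems 1 and 2 for $q_t$ in place of $p_t(0,0)$. Put
$$v_t=t^{2/(b+2)},$$
which equals $t^{4/(d+2)}$ for balls and $t^{2/3}$ for cubes. It satisfies $v_t/t=v_t^{-b/2}$. For $t\ge1$ and $M\ge4$, choose
$$v=\max\{1,v_t/M\},\qquad\varepsilon=M^{-3/b}v_t^{-1/2}.\tag{6.1}$$
We take $M$ large enough that $\varepsilon\le1/4$.

If $v>1$, Proposition 4.1 gives
$$\mathbb P_{\rm IIC}\big(\mathsf V(t/v)<v\big)\le C(v/t)^{1/b}\sqrt v\le CM^{-1/2}.$$
So, with probability at least $1-CM^{-1/2}$, Propositions 3.1 and 5.1 both apply. On this event
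$$q_t\le C_1M/v_t,\tag{6.2}$$
and, since $\varepsilon^b=M^{-3}v_t/t$, the function $f$ of Proposition 5.1 satisfies
$$\big|1-\langle P_t\phi,f\rangle\big|^2\le\begin{cases}C/M&\text{for balls,}\\CM^{-1}\log(M/\varepsilon)&\text{for cubes.}\end{cases}\tag{6.3}$$
Whenever the right side of (6.3) is at most $1/4$, the Cauchy–Schwarz inequality gives
$$q_t\ge q_{2t}=\|P_t\phi\|_2^2\ge\frac1{4\|f\|_2^2}\ge\frac{c}{M^{1+6/b}\,v_t}.\tag{6.4}$$

*Proof of Theorem 2.* Take $t=2^j$ and $M=j^3$. The right side of (6.3) is $O(j^{-2})$, and the failure probabilities $Cj^{-3/2}$ are summable. By the Borel–Cantelli lemma, almost surely (6.2) and (6.4) hold for all large $j$. Since $q_t$ is monotone, $q_t=v_t^{-1}(\log t)^{O(1)}$ almost surely. ∎

*Proof of Theorem 1.* **Step 1. Quenched bounds.** The almost sure limit follows exactly as for Theorem 2. Since $1+6/\beta\le4$, the estimates (6.2) and (6.4) also give (1.1).

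**Step 2. Annealed upper bound.** For $1<w\le t$, Propositions 3.1 and 4.1 give
$$\mathbb P_{\rm IIC}(q_t>C_1/w)\le Cw^{1/2+1/\beta}t^{-1/\beta}.$$
We always have $q_t\le C_1$. Summing over $w=2^j\le t$,
$$\mathbb E_{\rm IIC}\,q_t\le\frac Ct+Ct^{-1/\beta}\sum_{j\ge1}2^{-j(1/2-1/\beta)}\le Ct^{-1/\beta}.$$
The series converges because $\beta>2$. As $1/\beta=2/(d-2)$, this is the upper bound in (1.2).

**Step 3. Annealed lower bound.** We isolate the starting grain, as Fontes and Mathieu [FM] did for random conductances. For $0<\delta\le1/4$, let $F_\delta$ be the event that $0$ has exactly one neighbor, and that this neighbor is at distance at least $1-\delta$. We claim that
$$\mathbb P_{\rm IIC}(F_\delta)\ge c\delta.\tag{6.5}$$

Let $\eta'=\eta\setminus B_1$. Let $\mathcal C'$ be the set of points connected, within $\eta'$, to a point of $\eta'\cap B_2$. Since $\mathcal C\subset(\eta^0\cap B_1)\cup\mathcal C'$, we have $\mathbb E_\lambda|\mathcal C'|\ge\chi-C$.

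Partition $B_2\setminus B_1$ into finitely many cells of positive volume and diameter less than $1/4$. If every cell contains a point of $\eta'$, then $\mathcal C'\subset\mathcal C(y;\eta')$ whenever $3/4\le|y|<1$. For $\lambda\ge\lambda_c/2$, the FKG inequality therefore gives $\mathbb E_\lambda|\mathcal C(y;\eta')|\ge c(\chi-C)$. Hence
$$\mathbb Q_\lambda(F_\delta)\ge\frac{\lambda e^{-\lambda\operatorname{vol}(B_1)}}{\chi}\int_{B_1\setminus B_{1-\delta}}\mathbb E_\lambda|\mathcal C(y;\eta')|\,dy\ge c\delta\,(1-C/\chi).$$
Letting $\lambda\uparrow\lambda_c$ proves (6.5).

On $F_\delta$, Lemma 5.4 with $S=\{0\}$ gives $f$ with $\langle\phi,f\rangle=1$, $\|f\|_2^2\le C$ and $\mathcal E(f)\le C\delta^\beta$. Choose $\delta=c't^{-1/\beta}$ with $c'$ small. Then (3.1) with $v=1$ gives $\langle P_t\phi,f\rangle\ge1/2$, so $q_t\ge q_{2t}\ge c$ on $F_\delta$. With (6.5), this is the lower bound in (1.2). ∎

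*Proof of Theorem 3.* Let $R_t=t^{1/(d+2)}=v_t^{1/4}$. Fix a large $M$, let $t$ be large depending on $M$, and use the parameters (6.1). Each estimate below holds with $\mathbb P_{\rm IIC}$-probability at least $1-CM^{-1/2}$.

**Step 1. The ant is not too close.** By (2.7) and Markov's inequality, $\operatorname{vol}(D\cap B_{R_t/M})\le CM^{-3}v_t$. Together with (6.2), this gives
$$\int_{D\cap B_{R_t/M}}P_t\phi\le\big(q_{2t}\cdot CM^{-3}v_t\big)^{1/2}\le C/M.$$

**Step 2. The ant is not too far.** In Proposition 5.1, take $R=M^{13}R_t$ and $\zeta=M^{-5}$. Then $\varepsilon R^2\ge M^{24}$, so the additional cost in probability is at most $C/M$. Since $\varepsilon^{-2}\le M^3v_t$, the integral in (5.1) is at most $CM^{-2}v_t$. By (6.2) and (6.3),
$$\int_{D\cap B_{2R+2}}P_t\phi\ \ge\ \langle P_t\phi,f\rangle-\big(q_{2t}\cdot CM^{-2}v_t\big)^{1/2}\ \ge\ 1-CM^{-1/2}.$$

**Step 3. Conclusion.** Let $A=D\cap(B_{2R+2}\setminus B_{R_t/M})$ and $u(\tau,x)=1-P_\tau\mathbf 1_A(x)$. This is a non-negative solution of the heat equation. Steps 1 and 2 give $\langle\phi,u(t,\cdot)\rangle\le CM^{-1/2}$. By (2.8), $u(t-1,0)\le CM^{-1/2}$, that is,
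$$\mathbf P_0\big(R_t/M\le|X_{t-1}|<2M^{13}R_t+2\big)\ge1-CM^{-1/2}.$$
Taking expectations, and letting $t\to\infty$ and then $M\to\infty$, proves the theorem. ∎

## 7. Appendix

We deduce Proposition 2.1 from [HHLM]. Rescale space so that the connection function $\varphi$, the indicator of the set of neighbors of $0$, has integral $1$. Let $r_d$ be the radius of the Euclidean ball of volume $1$. Hypothesis (H1) of [HHLM] asks that $\varphi$ have a finite second moment, and that the following hold for some $g(d)\to0$ decaying at most exponentially:

1. $\varphi^{*n}\le g(d)$ for all $n\ge3$.
2. $\varphi*\varphi\le g(d)$ outside a centered Euclidean ball of radius less than $r_d$.
3. $1-\widehat\varphi(k)\ge c\min\{|k|^2,1\}$, with $c$ independent of $d$.

Under (H1) and for large $d$, [HHLM, Theorem 1.3] gives $\chi(\lambda)\le C(\lambda_c-\lambda)^{-1}$. Balls satisfy (H1) by [HHLM, Proposition 1.1].

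For cubes, which are also studied in [DH], we check (H1) directly. Here $\varphi=\mathbf 1_{[-1/2,1/2]^d}$. For $n\ge3$ we have $\varphi^{*n}\le(3/4)^d$. Next,
$$\varphi*\varphi(x)=\prod_i(1-|x_i|)_+\le e^{-|x|},$$
and $r_d\ge c\sqrt d$. So conditions 1 and 2 hold with $g(d)=\max\{(3/4)^d,e^{-r_d/2}\}$. Condition 3 follows from
$$|\widehat\varphi(k)|=\prod_i\Big|\frac{\sin(k_i/2)}{k_i/2}\Big|\le\exp\Big(-c\sum_i\min\{k_i^2,1\}\Big)\le\exp\big(-c\min\{|k|^2,1\}\big).$$

It remains to prove (2.1). If $\tau_\lambda$ is the two-point function, then $\widehat\Theta_\lambda=1+\lambda\widehat\tau_\lambda$. The infrared bound [HHLM, Theorem 1.2] states that $\lambda|\widehat\tau_\lambda(k)|\le C/(1-\widehat\varphi(k))$. With condition 3, this is the first bound in (2.1).

The lace expansion [HHLM, Section 5] provides functions $\Pi_\lambda$ such that, uniformly in $\lambda<\lambda_c$,
$$\widehat\Theta_\lambda=\frac1{1-\lambda(\widehat\varphi+\widehat\Pi_\lambda)},\qquad\big|\widehat\Pi_\lambda(0)-\widehat\Pi_\lambda(k)\big|\le C\big(1-\widehat\varphi(k)\big).$$
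Since $|\widehat\Theta_\lambda|\le\chi$, it follows that
$$\int(1-\cos k\cdot x)\,\Theta_\lambda(dx)=\widehat\Theta_\lambda(0)-\widehat\Theta_\lambda(k)\le C\chi^2|k|^2.$$
Divide by $|k|^2$ and let $k\to0$ along each coordinate axis. Fatou's lemma gives the second bound in (2.1). ∎
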